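\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\N{\mathbf N}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Int{\operatorname{int}}
\newcommand\SO{\operatorname{SO}}
\newcommand\id{\operatorname{id}}

\title[On distortion of volume-preserving diffeomorphisms]{On distortion in groups of volume-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least three with a volume form. We construct an ergodic volume-preserving smooth diffeomorphism of $M$ which is distorted, as strongly as one wishes, in a finitely generated group of volume-preserving diffeomorphisms. There are also such distorted elements supported in any given ball.

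Thus the nondistortion theorems for area-preserving and Hamiltonian diffeomorphisms have no volume-preserving analogue on any such manifold. This answers in the negative a question of Polterovich from 2002 about growth bounds. We also prove that a recurrent aperiodic volume-preserving diffeomorphism isotopic to the identity is distorted if and only if its flux has finite order.
\end{abstract}

\maketitle

\section{Introduction and the main results}\label{S:intro}

Let $M$ be a closed connected manifold of dimension $n\geq 3$ with a volume form $\mu$. Let $\Diff_0(M,\mu)$ be the identity component of the group of smooth diffeomorphisms preserving $\mu$, with the $C^\infty$ topology. Throughout, $G\subset\Diff_0(M,\mu)$ is the kernel of the flux homomorphism. It is a closed subgroup (see Section~\ref{S:appendix}).

Let $w\colon\N\to\R$ be a function tending to infinity. We call an element $f$ of a group {\bf $w$-distorted} if the group has a finite subset $S$ containing $f$ such that
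$$
|f^k|_S\leq w(k)\qquad\text{for infinitely many }k,
$$
where $|\cdot|_S$ is the word norm. For $w(k)=\sqrt k$ this already implies that $f$ is distorted in the usual sense, which is recalled in Section~\ref{SS:distortion}. Our main result, proved in Section~\ref{S:proof}, says that $w$ can be arbitrary.

\begin{theorem}\label{T:main}
Let $D$ be either $M$ or a smoothly embedded closed $n$-ball in $M$, and let $w$ tend to infinity. There is an element $f\in G$, supported in $D$, such that
\begin{enumerate}
\item $f$ is $w$-distorted in $G$;
\item $f$ is ergodic with respect to $\mu|_D$, and in particular has infinite order.
\end{enumerate}
Moreover, $f$ is a $C^\infty$-limit of time-one maps of volume-preserving flows supported in $D$.
\end{theorem}

The first consequence concerns the growth sequence
$$
\Gamma_k(f):=\max\left(\|df^k\|_\infty,\|df^{-k}\|_\infty\right).
$$
Following Polterovich \cite[1.4.G]{Pol}, an increasing function $W$ tending to infinity is a {\bf growth bound} for a group of diffeomorphisms if $\inf_k\Gamma_k(f)/W(k)>0$ for every nontrivial element $f$. On a closed symplectic manifold with $\pi_2=0$, he found a growth bound for the identity component of the group of symplectic diffeomorphisms fixing a point. He posed as an open problem \cite[1.4.G(iv)]{Pol} whether there is any closed manifold of dimension at least three on which the corresponding volume-preserving group has a growth bound. There is none.

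\begin{corollary}\label{C:growth}
Let $x_0\in M$. The identity component of the group of volume-preserving diffeomorphisms of $M$ fixing $x_0$ admits no growth bound.
\end{corollary}

\begin{proof}
Given $W$, apply Theorem~\ref{T:main} to a ball $D$ missing $x_0$ and to a function $w$ equal to $\sqrt{\log W}$ for large $k$. By the last sentence of the theorem, $f$ belongs to the group in question. By the chain rule $\Gamma_k(f)\leq C^{|f^k|_S}$, where $C$ depends only on $S$. Hence $\Gamma_k(f)/W(k)$ tends to zero along a subsequence.
\end{proof}

Together with the theorem of Franks and Handel, we obtain a sharp dividing line.

\begin{corollary}\label{C:dimension}
Let $X$ be a closed connected manifold of positive dimension with a volume form $\nu$. The group $\Diff_0(X,\nu)$ contains a distorted element of infinite order with at least three fixed points if and only if $\dim X\geq 3$.
\end{corollary}

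\begin{proof}
In dimension one the group consists of rotations. In dimension two such elements are excluded by \cite{FH}. In higher dimensions apply Theorem~\ref{T:main} to a ball.
\end{proof}

The method also decides distortion for a natural class of diffeomorphisms. Call $f$ {\bf recurrent} if $f^{k_i}\to\id$ in the $C^\infty$ topology for some $k_i\to\infty$, and {\bf aperiodic} if its periodic points form a set of measure zero. The next result is proved in Section~\ref{SS:recurrent}.

\begin{theorem}\label{T:recurrent}
A recurrent aperiodic element $f$ is distorted in $\Diff_0(M,\mu)$ if and only if its flux has finite order. If the flux vanishes, then $f$ is $w$-distorted in $G$ for every $w$ tending to infinity.
\end{theorem}

\begin{example}
A rotation of the round sphere $\mathbf S^n$, $n\geq3$, of infinite order is distorted in the volume-preserving group. A translation of the torus $\mathbf T^n$ of infinite order is not, although it is distorted in the group of all diffeomorphisms by \cite{Mil}.
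\hfill$\diamondsuit$
\end{example}

\subsection{Distortion and invariant measures}\label{SS:distortion}
An element $f$ of a group is {\bf distorted} if $|f^k|_S/k\to0$ for some finite subset $S$ containing $f$. The limit always exists by subadditivity, so it can be tested on a subsequence. In the definition of $w$-distortion the subsequence cannot be avoided. Indeed, balls in a finitely generated group grow at most exponentially, so an element of infinite order cannot satisfy $|f^k|_S=o(\log k)$.

Invariant measures are the main known source of obstructions to distortion. They were used for surfaces by Franks and Handel \cite{FH} and by Gambaudo and Ghys \cite{GG}, while Polterovich \cite{Pol} used the symplectic action. These results restrict actions of lattices, as predicted by the Zimmer program. Gal and K\k edra \cite{GK} showed that, in any dimension, a homeomorphism with two invariant measures which are told apart by a degree one cohomology class is undistorted. A version for quasimorphisms is given in \cite{BKMS}.

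This leaves open whether preserving a volume form is by itself an obstruction in higher dimensions, at least on manifolds with a large fundamental group or without symmetries. Theorem~\ref{T:main} shows that it never is. Our results say nothing about the other problem raised in \cite[1.4.C]{Pol}, on linear growth of Hamiltonian diffeomorphisms; see Remark~\ref{R:ham}.

\subsection*{Historical remarks}
Without an invariant volume, arbitrarily strong distortion is known. Calegari and Freedman \cite{CF} obtained it for rotations of $\mathbf S^2$ and for all homeomorphisms of spheres. Avila \cite{Av} obtained it for recurrent circle diffeomorphisms, and Militon \cite{Mil} for recurrent diffeomorphisms of any closed manifold. Polterovich and Sodin \cite{PS} proved the nonconservative analogue of Corollary~\ref{C:growth}. In the conservative setting, Borichev \cite{Bor} constructed slowly growing diffeomorphisms of the two-torus; these have no fixed points. Actions of nilpotent and solvable groups give distorted volume-preserving diffeomorphisms of certain manifolds. We know of no earlier example of infinite order on, say, a closed hyperbolic three-manifold.

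Our construction is an instance of the conjugation method of Anosov and Katok \cite{AK}, which in its usual form needs a circle action on $M$. Anosov \cite{An} adapted it to build ergodic flows on all manifolds of dimension at least three. To control the iterates near the places where a local circle action is cut off, we use the cancellation familiar from Wilson's plug \cite{Wil}.

Encoding a sequence of small diffeomorphisms in a few generators, by infinite products and commutators, is the idea of \cite{CF,Av,Mil}. Those papers shrink supports by a contraction, which is impossible here. We can store only a finite total volume, and we reduce to this case with Rokhlin towers, in the spirit of Fathi \cite{Fa}.

\section{Proof of the main theorem}\label{S:proof}

We fix $D$ and $w$ as in Theorem~\ref{T:main}. The words ``small'' and ``close'' refer to the $C^\infty$ topology. The standard facts about volume-preserving isotopies that we need are collected in Section~\ref{S:appendix}.

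\subsection{Twists of a ball}\label{SS:twists}
Choose an open set $B\subset D$ of full measure in $D$ and diffeomorphic to $\R^n$. If $D$ is a ball take its interior, and if $D=M$ take the complement of a cut locus. By Greene and Shiohama \cite{GS}, two volume forms on $\R^m$, $m\geq2$, with the same finite total volume are diffeomorphic. So we may identify $B$ with the open unit ball of $\R^n$, in such a way that $\mu$ is a constant multiple of the standard form. Diffeomorphisms and vector fields with compact support in $B$ are extended trivially to $M$.

Put $K_a:=\{|x|\leq a\}$ for $0<a<1$. Let $\Theta$ generate the rotation in the $(x_1,x_2)$-plane with period one, and let $\theta\in\R/\Z$ be the corresponding angle. Write $x'=(x_1,\dots,x_{n-1})$ and define $t$ by
$$
x_n=(2t-1)\sqrt{1-|x'|^2}.
$$
The coordinates $(t,x')$ identify $B$ with $(0,1)\times Y$, where $Y$ is an open ball of dimension $n-1$, and $\mu=dt\wedge\nu$ for a volume form $\nu$ on $Y$. Put $Z:=\partial_t$. Since $n\geq3$, the field $\Theta$ acts on the factor $Y$ alone.

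Similarly, the slit ball $\{0<\theta<1\}$ is $(0,1)\times Y^*$, where $Y^*$ is an open half-ball of dimension $n-1$, and $\mu=d\theta\wedge\nu^*$ on it. The forms $\nu$ and $\nu^*$ have the same total volume. Applying \cite{GS} to them, we get a volume-preserving embedding
\begin{equation}\label{Eq:e}
e\colon B\to B\qquad\text{with}\qquad e_*Z=\Theta.
\end{equation}

Fix a smooth function $\rho\colon\R\to[0,1]$ equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. For $0<a<1$ put
$$
\rho_a(x):=\rho\Big(\frac{|x|-a}{1-a}\Big),\qquad
\xi_a(t,x'):=\beta_a(t)\int_0^1\rho_a(s,x')\,ds,\qquad
\chi_a:=\rho_a-\xi_a.
$$
Here $\beta_a$ is a smooth function of integral one with compact support in $\{a<2t-1<1\}$. Since $|x|\geq|2t-1|$, the function $\xi_a$ has compact support in $B\setminus K_a$. Thus $\chi_a$ is $\Theta$-invariant, has compact support in $B$, equals $1$ near $K_a$, and satisfies
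\begin{equation}\label{Eq:zero}
\int_0^1\chi_a(t,x')\,dt=0\qquad\text{for all }x'.
\end{equation}

Let $R_a^\alpha$ be the time-$\alpha$ map of the divergence-free field $\chi_a\Theta$. On $K_a$ it is the rotation by $\alpha$ turns. A {\bf twist} is a diffeomorphism $HR_a^\alpha H^{-1}$, where $H$ is a volume-preserving diffeomorphism of $B$ with compact support. Twists belong to $G$, since $H^{n-1}_c(B;\R)=0$. Let $\mathcal A\subset G$ be the closure of the set of twists. It is a Baire space, and its elements are supported in $D$.

The following lemma is the heart of the construction.

\begin{lemma}\label{L:approx}
Let $f_0=HR_a^\alpha H^{-1}$ be a twist. For every $b$ sufficiently close to $1$ there are twists $f_k=H_kR_b^{1/k}H_k^{-1}$, $k\geq1$, and a compactly supported volume-preserving diffeomorphism $\bar H$ of $B$ such that
\begin{enumerate}
\item $f_k\to f_0$ as $k\to\infty$;
\item $f_k^{\,k}=\bar HR_b^1\bar H^{-1}$ for every $k$;
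\item $H(K_a)\subset\bar H(K_b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Eq:zero}, the $\Theta$-invariant function $\zeta(t,x'):=\int_0^t\chi_a(s,x')\,ds$ has compact support in $B$. Let $h_s$ be the flow of $\zeta\Theta$. It adds $s\zeta$ to the angle $\theta$, and $Z\zeta=\chi_a$, so
\begin{equation}\label{Eq:push}
(h_s)_*Z=Z+s\chi_a\Theta.
\end{equation}
Let $K=K_{a'}$ be a ball whose interior contains the supports of $\zeta$ and $\chi_a$. By Lemma~\ref{L:extend}, the restriction $e|_K$ extends to a volume-preserving diffeomorphism $\psi$ of $B$ with compact support. Let $b$ be so close to $1$ that $\psi(K)\subset K_b$, and put $X:=\psi^*(\chi_b\Theta)$.

By \eqref{Eq:e} we have $X=Z$ on $K$. As $h_s$ is supported in $K$, formula \eqref{Eq:push} gives $(h_s)_*X=X+s\chi_a\Theta$ everywhere. For $s=k\alpha$ this reads
$$
(h_{k\alpha})_*\Big(\frac1kX\Big)=\alpha\chi_a\Theta+\frac1kX.
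$$
Put $H_k:=Hh_{k\alpha}\psi^{-1}$ and $\bar H:=H\psi^{-1}$. Then $H^{-1}f_kH$ is the time-one map of the right-hand side, which proves (1).

The time-one map of $X$ is $\psi^{-1}R_b^1\psi$. It is the identity on $\psi^{-1}(K_b)\supset K$, and therefore commutes with $h_{k\alpha}$. This proves (2), and (3) follows from $K_a\subset K\subset\psi^{-1}(K_b)$.
\end{proof}

The map $R_b^2$ is the identity on $K_b$, but the flow defining it is not. The belt trick repairs this.

\begin{lemma}\label{L:belt}
There is $N_1$, independent of $b$, such that $R_b^2$ is a product of $N_1$ time-one maps of volume-preserving flows with compact support in $B\setminus K_b$.
\end{lemma}

\begin{proof}
The map $R_b^2$ is the product of the time-two maps of the commuting fields $-\xi_b\Theta$ and $\rho_b\Theta$. The first is of the required form. The second is
$$
x\mapsto A\Big(\frac{|x|-b}{1-b}\Big)x,
$$
where $A(s)\in\SO(n)$ is the rotation by $2\rho(s)$ turns. The loop $A$ does not depend on $b$, equals the identity outside a compact subset of $(0,1)$, and is contractible because $\pi_1(\SO(n))=\Z/2$.

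Subdividing a contraction, we write $A$ as a finite product of loops $\exp\alpha_i$ with $\alpha_i\in C_c^\infty((0,1),\mathfrak{so}(n))$. The vector fields $x\mapsto\alpha_i\big(\frac{|x|-b}{1-b}\big)x$ are divergence-free and have compact support in $B\setminus K_b$. Their time-one maps give the factorisation.
\end{proof}

\subsection{Small diffeomorphisms as balanced words}\label{SS:balanced}
A word is {\bf balanced} if the exponent sum of each of its letters is zero. Let $G_r$ be the Polish group of volume-preserving diffeomorphisms of $\R^n$ supported in $[-r,r]^n$.

\begin{lemma}\label{L:balanced}
There is $N_0\geq1$ with the following property. For every $r>0$ and every neighbourhood $U$ of the identity in $G_{2r}$, there are $m\in\N$ and a neighbourhood $V$ of the identity in $G_r$ such that each element of $V$ is a balanced word of length at most $m$ in $N_0$ elements of $U$.
\end{lemma}

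\begin{proof}
Conjugating by a homothety, we may assume that $r=1$. We may also assume that $U$ is open.

Let $G'$ be the group of endpoints of compactly supported volume-preserving isotopies of $(-2,2)^n$. Since $n\geq3$, it is simple by Thurston's theorem \cite[Chapter 5]{Ban}. Consider the commutators of time-one maps of flows in $G'$. They generate a nontrivial normal subgroup, and hence all of $G'$. By Lemma~\ref{L:small}(1), $G'$ contains a neighbourhood of the identity in $G_1$. By Baire's theorem there is $N$ such that the set $C_N$ of elements of $G_1$ which are products of $N$ such commutators is nonmeagre in $G_1$. This $N$ does not depend on $U$.

Let $A_m$ be the set of elements of $G_1$ which are balanced words of length at most $m$ in $2N$ elements of $U$. The time-one map of a flow is a power of an element of $U$, so $C_N\subset\bigcup_mA_m$. Hence some $A_m$ is nonmeagre. It is analytic, so it has the Baire property, and by Pettis' theorem $A_m^{-1}A_m$ is a neighbourhood of the identity \cite[21.6 and 9.9]{Kec}. Its elements are balanced words of length at most $2m$ in $N_0:=4N$ elements of $U$.
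\end{proof}

\subsection{Storing a finite volume of diffeomorphisms}\label{SS:storage}
Fix a chart identifying an open subset of $M$ with $(-30,30)^n$, in which $\mu$ is a constant multiple of the standard form. Let $e_1,\dots,e_n$ be the standard basis, and let $\Lambda:=\Z[\sqrt2]$, a dense subring of $\R$. Let $S_0\subset G$ be a finite set consisting of
\begin{itemize}
\item $2n$ elements which agree on $[-20,20]^n$ with the translations by $e_i$ and by $\sqrt2e_i$;
\item elements $p_1,\dots,p_l$ such that the sets $p_i\big((-\frac12,\frac12)^n\big)$ cover $M$.
\end{itemize}
The former are obtained by cutting off primitives of constant $(n-1)$-forms. The latter exist because $G$ is transitive on $M$.

Every $z\in\Lambda^n$ with $|z|_\infty\leq5$ is a sum of vectors $\pm e_i$ and $\pm\sqrt2e_i$. The summands can be ordered so that all partial sums lie in $[-5,5]^n$: in each coordinate, step towards zero for as long as a step in that direction remains. So we can fix a word $t_z$ in $S_0$ which is the translation by $z$ on $[-10,10]^n$. If $g$ is supported in this cube, then $g^z:=t_zgt_z^{-1}$ is its translate by $z$.

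For $r\in\Lambda\cap(0,\frac12)$, an {\bf $r$-cube} is a set $p_it_z\big((-r,r)^n\big)$ with $z\in r\Z^n$ and $|z|_\infty\leq1$. The $r$-cubes cover $M$. For fixed $i$, the concentric cubes of half the size are disjoint. Comparing volumes gives a constant $C_0$ with the following property:
\begin{equation}\label{Eq:count}
\begin{gathered}
\text{if $E\subset M$ is compact and $\mu(E)<\delta$, then for all small $r$}\\
\text{at most $C_0\delta r^{-n}$ of the $r$-cubes meet $E$.}
\end{gathered}
\end{equation}

Put $\lambda:=3-2\sqrt2\in\Lambda$, so that $0<\lambda<\frac15$, and
$$
\eta_j:=\Big(\frac{\lambda^j}{200N_0}\Big)^n,\qquad j\geq1.
$$

\begin{proposition}\label{P:storage}
For every $j\geq1$ and every positive $r\in\Lambda$ with $r^n\leq\eta_j$, there are a neighbourhood $V(j,r)$ of the identity in $G_r$ and a number $L(j,r)\geq1$ with the following property.

Suppose that for each $j$ we are given such a number $r_j$ and a set $F_j\subset V(j,r_j)$ with at most $\eta_jr_j^{-n}$ elements. Then there are $\mathsf a,\mathsf b\in G$ such that
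$$
|v|_{S_0\cup\{\mathsf a,\mathsf b\}}\leq L(j,r_j)\qquad\text{for all $j$ and all $v\in F_j$}.
$$
\end{proposition}

\begin{proof}
Let $U(j,r)$ be the set of those $u\in G_{2r}$ which lie in $G$ and satisfy $\|u-\id\|_{C^j}<2^{-j}$. It is a neighbourhood of the identity in $G_{2r}$ by Lemma~\ref{L:small}(1). Lemma~\ref{L:balanced}, applied to it, gives $V(j,r)$ and a bound $m(j,r)$.

Next choose $d\in\Lambda\cap(0,r)$ and $\sigma\in G\cap G_{4r}$ such that $\sigma$ is the translation by $de_1$ on $[-2r,2r]^n$ and $\|\sigma-\id\|_{C^j}<2^{-j}$. A cut-off translation with $d$ small enough will do. These choices depend only on $(j,r)$. We write $\sigma_j$ for the element chosen for $(j,r_j)$.

\smallskip\noindent
\emph{The generators.} A {\bf slot of level $j$} is a point $z\in\lambda^je_1+10r_j\Z^n$ with $|z-\lambda^je_1|_\infty\leq\lambda^j/20$. There are at least $(\lambda^j/200r_j)^n\geq N_0\,\#F_j$ of them. Write each element of $F_j$ as a balanced word in $N_0$ elements of $U(j,r_j)$, and assign all these letters to distinct slots of level $j$. Let $u_z$ be the letter assigned to $z$, with $u_z=\id$ for unused slots. Put
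$$
\mathsf a:=\prod_{z}(u_z)^z,\qquad \mathsf b:=\prod_{j}(\sigma_j)^{\lambda^je_2}.
$$

Since $r_j\leq\lambda^j/200$, the cubes $z+[-4r_j,4r_j]^n$ around the slots of level $j$ are pairwise disjoint and lie in $\{|x-\lambda^je_1|_\infty\leq\lambda^j/10\}$. These larger cubes are disjoint for different $j$ and lie in the cone $\{|x_2|\leq x_1/9\}$. The factors of $\mathsf b$ have disjoint supports too. In both products the factors of level $j$ are $2^{-j}$-close to the identity in $C^j$. So the products converge in the $C^\infty$ topology to elements of $G$.

\smallskip\noindent
\emph{Isolating a slot.} Let $z$ be a slot of level $j$. Write $u=u_z$ and $r=r_j$, and let $d$ be the number chosen for $(j,r)$. The translate of $\mathsf b$ by $z-\lambda^je_2$ is the product of $(\sigma_j)^z$ and of the translates of $\sigma_i$ by $z+(\lambda^i-\lambda^j)e_2$ for $i\neq j$.

Put $s=\max(\lambda^i,\lambda^j)$. On the support of such a factor we have
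$$
|x_2|\geq\Big(1-\lambda-\frac1{20}-\frac1{50}\Big)s>\frac s2\qquad\text{and}\qquad x_1<2s.
$$
So these supports miss the cone, and hence the support of $\mathsf a$. The support of $(\sigma_j)^z$ meets the support of no factor of $\mathsf a$ other than $u^z$. Therefore, with $[g,h]=ghg^{-1}h^{-1}$,
$$
\big[\mathsf a,\mathsf b^{\,z-\lambda^je_2}\big]=[u,\sigma_j]^z,
\qquad\text{where}\qquad
[u,\sigma_j]=u\,(u^{de_1})^{-1}.
$$
Translating back, we express $c:=u\,(u^{de_1})^{-1}$ as a word in $S_0\cup\{\mathsf a,\mathsf b\}$. For $p\in\N$ with $pd\leq5$, the product of its translates telescopes:
\begin{equation}\label{Eq:telescope}
c\,c^{de_1}\cdots c^{(p-1)de_1}=u\,(u^{pde_1})^{-1}.
\end{equation}

\smallskip\noindent
\emph{Recovering the elements of $F_j$.} Let $v=W(u_1,\dots,u_{N_0})\in F_j$, where $W$ is the chosen balanced word. For $i=1,\dots,N_0$ choose an integer $q_i$ with $6ir\leq q_id\leq(6i+1)r$, and put $y_i:=(u_i^{\,q_ide_1})^{-1}$. The supports of the $y_i$ are disjoint from one another and from $[-2r,2r]^n$. Since $W$ is balanced,
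$$
v=W(u_1y_1,\dots,u_{N_0}y_{N_0}).
$$
By \eqref{Eq:telescope}, each $u_iy_i$ is a word in $S_0\cup\{\mathsf a,\mathsf b\}$. The translations used in it come from a finite list determined by $(j,r)$, and $W$ has length at most $m(j,r)$. So the length of $v$ is bounded in terms of $(j,r)$ alone.
\end{proof}

Call $f\in G$ {\bf $j$-good} if there are $k\geq j$, a positive $r\in\Lambda$ with $r^n\leq\eta_j$, and a set $F\subset V(j,r)$ with at most $\eta_jr^{-n}$ elements, such that $f^k$ is a word of length at most $w(k)/L(j,r)$ in $S_0\cup\{f\}\cup F$. Proposition~\ref{P:storage}, with $S=S_0\cup\{\mathsf a,\mathsf b,f\}$, has the following immediate consequence.

\begin{corollary}\label{C:good}
An element of $G$ which is $j$-good for every $j$ is $w$-distorted in $G$.\qed
\end{corollary}

\subsection{Towers}\label{SS:towers}
Fragmenting a small diffeomorphism of $D$ takes a definite volume of cubes, which is more than we can store. However, a power of $f$ commutes with $f$. So on a tower for $f$ it is determined by its restriction to the base, and the base has small volume. Put
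$$
\delta_j:=\frac{\eta_j}{(N_1+2)C_0}.
$$

\begin{proposition}\label{P:tower}
Let $f_0\in G$ be supported in $D$, and let $P\subset\Int D$ be a finite disjoint union of smooth closed balls. Assume that the sets $P,f_0P,\dots,f_0^{q-1}P$ are pairwise disjoint, that their union $T$ satisfies $\mu(D\setminus T)<\delta_j$, and that $\mu(P)<\delta_j$. Let $\tau$ be a product of at most $N_1$ time-one maps of flows in $G$ supported in $D\setminus\Int T$.

Then there are $k_0\in\N$ and open neighbourhoods $\mathcal N$ of $f_0$ and $\mathcal N'$ of $\tau$ with the following property. If $f\in\mathcal N$ is supported in $D$ and $f^k\in\mathcal N'$ for some $k\geq k_0$, then $f$ is $j$-good.
\end{proposition}

\begin{proof}
Shrink the balls of $P$ slightly, twice, to get $P''\subset\Int P'$ and $P'\subset\Int P$ such that
$$
E:=D\setminus\bigcup_{i<q}f_0^i(\Int P'')
$$
has measure less than $\delta_j$. As $n\geq3$, removing disjoint balls does not change the first homology. Hence Lemma~\ref{L:fragment} applies to both $P$ and $E$.

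By \eqref{Eq:count}, we can fix a positive $r\in\Lambda$ with $r^n\leq\eta_j$ such that each of $P$ and $E$ meets at most $C_0\delta_jr^{-n}$ of the $r$-cubes. By Lemma~\ref{L:fragment}, a sufficiently small element of $G$ supported in $P$ or in $E$ is a product of small elements, one for each of these cubes. Conjugating each factor by the corresponding $p_it_z$, we get:

\begin{quote}
$(*)$ every sufficiently small element of $G$ supported in $P$ or in $E$ is given by a fixed word in $S_0$ and in at most $C_0\delta_jr^{-n}$ elements of $V(j,r)$.
\end{quote}

Each factor of $\tau$ is a power of an arbitrarily small element of $G$ supported in $E$. So $\tau$ is a word in $S_0$ and at most $N_1C_0\delta_jr^{-n}$ elements of $V(j,r)$. We fix this expression.

Now let $f$ be supported in $D$ and close to $f_0$, and let $g=f^k$ be close to $\tau$. Since $\tau$ is the identity on $T$, the map $g$ is close to the identity on $P$. By Lemma~\ref{L:small}(2), there is a small $u\in G$ supported in $P$ with $u=g$ on $P'$. Put
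$$
U:=\prod_{i<q}f^iuf^{-i},\qquad g':=\tau^{-1}U^{-1}g.
$$
If $f$ is close enough to $f_0$, then the sets $f^iP$, $i<q$, are pairwise disjoint and $f^iP'\supset f_0^iP''$. On $f^iP'$ we have
$$
U=f^iuf^{-i}=f^igf^{-i}=g.
$$
Hence $g'$ is the identity on each $f_0^iP''$, so it is supported in $E$. As $(f,g)\to(f_0,\tau)$, both $u$ and $g'$ tend to the identity. We choose $\mathcal N$ and $\mathcal N'$ so small that all of this holds and $(*)$ applies to $u$ and to $g'$.

Then $f^k=U\tau g'$ is a word in $S_0$, in $f$, and in at most
$$
(N_1+2)C_0\delta_jr^{-n}=\eta_jr^{-n}
$$
elements of $V(j,r)$. Its length $m$ depends neither on $f$ nor on $k$. It remains to choose $k_0\geq j$ so that $w(k)\geq mL(j,r)$ for all $k\geq k_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:main}
We show that each of the two required properties holds on a residual subset of $\mathcal A$. The theorem then follows from Baire's theorem, since every element of $\mathcal A$ is a limit of twists, and twists are time-one maps of flows supported in $D$.

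By Lemma~\ref{L:approx}, every nonempty open set $\mathcal O\subset\mathcal A$ contains a twist
\begin{equation}\label{Eq:f0}
f_0=HR_a^{1/q}H^{-1}
\end{equation}
with $a$ as close to $1$, and the integer $q\geq2$ as large, as we please. The sector $\Sigma:=\Int K_a\cap\{0<\theta<1/q\}$ is convex. Its images under the first $q$ powers of $R_a^{1/q}$ are disjoint and fill $K_a$ up to a null set.

\smallskip\noindent
\emph{Distortion.} Fix $j$ and $\mathcal O$. Choose $f_0\in\mathcal O$ as in \eqref{Eq:f0} with $\mu(B\setminus K_a)<\delta_j$ and $\mu(D)/q<\delta_j$. Let $P$ be the image under $H$ of a smooth closed ball which fills almost all of $\Sigma$. Then the tower $T=\bigcup_{i<q}f_0^iP$ lies in $H(K_a)$, and $\mu(P)<\delta_j$ and $\mu(D\setminus T)<\delta_j$.

Apply Lemma~\ref{L:approx} once more, now to $f_0$. We obtain twists $f_k\to f_0$ such that
$$
f_k^{\,2k}=\tau:=\bar HR_b^2\bar H^{-1}\quad\text{for every }k,\qquad T\subset\bar H(K_b).
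$$
By Lemma~\ref{L:belt}, $\tau$ satisfies the hypothesis of Proposition~\ref{P:tower}. Let $k_0$, $\mathcal N$ and $\mathcal N'$ be given by that proposition. For large $k\geq k_0$, the open set
$$
\{f\in\mathcal O\cap\mathcal N\mid f^{2k}\in\mathcal N'\}
$$
contains $f_k$, and it consists of $j$-good elements. So the $j$-good elements contain an open dense subset of $\mathcal A$. By Corollary~\ref{C:good}, the $w$-distorted elements are residual.

\smallskip\noindent
\emph{Ergodicity.} This is the argument of \cite{AK}. Let $\varphi\in C(D)$ have mean zero, and let $\epsilon>0$. The set $\mathcal E(\varphi,\epsilon)$ of all $f\in\mathcal A$ such that
$$
\Big\|\frac1m\sum_{i<m}\varphi\circ f^i\Big\|_{L^1(D)}<\epsilon\qquad\text{for some }m
$$
is open. For such $f$, the conditional expectation of $\varphi$ with respect to the invariant sets has norm less than $\epsilon$. Let $\varphi$ run through a countable dense set of functions of mean zero, and let $\epsilon$ run through the positive rationals. The intersection of the sets $\mathcal E(\varphi,\epsilon)$ then consists of ergodic maps. So it suffices to show that each of them is dense.

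Take $f_0\in\mathcal O$ as in \eqref{Eq:f0}, with $a$ close to $1$. Let $\varphi_q$ be the average of $\varphi\circ H$ over the rotations by multiples of $1/q$ of a turn. We claim that there is a compactly supported volume-preserving diffeomorphism $u$ of $\Sigma$ such that $\varphi_q\circ u$ is as close as we please, in $L^1(\Sigma)$, to a function of $\theta$ alone.

To see this, approximate $\varphi_q$ by a function with finitely many values, and cut $\Sigma$ into subsectors having the same measures as its level sets. Approximate each subsector and the corresponding level set in measure by equal numbers of small congruent cubes with rounded corners, the cubes in each of the two families being disjoint. By Lemma~\ref{L:extend}, some $u$ carries the first family onto the second. This proves the claim.

Extend $u$ to $K_a$ so that it commutes with the rotation by $1/q$ of a turn, and by the identity elsewhere. It commutes with $R_a^{1/q}$. Hence the twist
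$$
f:=HuR_a^\alpha(Hu)^{-1}
$$
lies in $\mathcal O$ when $\alpha$ is close to $1/q$. Take $\alpha$ irrational. On $H(K_a)$, the Birkhoff averages of $\varphi$ converge to the averages of $\varphi\circ Hu$ over the circles of $\Theta$. These equal the averages of $\varphi_q\circ u$ over the arcs of those circles in $\Sigma$. So they are close in $L^1$ to a constant, which we may take to be the mean of $\varphi$ over $H(K_a)$. Both this mean and $\mu(D\setminus H(K_a))$ tend to zero as $a\to1$. Thus $f\in\mathcal E(\varphi,\epsilon)$ for suitable choices.\qed

\section{Further results}\label{S:further}

\subsection{Recurrent diffeomorphisms}\label{SS:recurrent}

\begin{proof}[Proof of Theorem~\ref{T:recurrent}]
The flux is a homomorphism to an abelian group, and elements of infinite order in abelian groups are undistorted. So the flux of a distorted element has finite order. Conversely, if the flux of $f$ has finite order, then a positive power of $f$ lies in $G$. This power is recurrent and aperiodic, and $f$ is distorted if the power is. So it suffices to prove the second assertion.

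Let $f\in G$ be recurrent and aperiodic, and put $D=M$. Fix $j$ and an integer $q>\mu(M)/\delta_j$. By Rokhlin's lemma and the regularity of $\mu$, there is a compact set $A$ such that $A,fA,\dots,f^{q-1}A$ are pairwise disjoint and the complement of their union has measure less than $\delta_j$. A small open neighbourhood of $A$ has the same two properties. By Vitali's covering theorem, so has some finite disjoint union $P$ of closed balls in this neighbourhood. Moreover $\mu(P)\leq\mu(M)/q<\delta_j$.

Apply Proposition~\ref{P:tower} with $f_0=f$ and $\tau=\id$. By recurrence, $f^k\in\mathcal N'$ for some $k\geq k_0$, so $f$ is $j$-good. As $j$ is arbitrary, Corollary~\ref{C:good} finishes the proof.
\end{proof}

\subsection{Growth of higher derivatives}
Corollary~\ref{C:growth} can be proved without word lengths, and so without Thurston's theorem. The direct argument controls all derivatives at once. We measure $C^j$-norms of maps using an embedding of $M$ in a Euclidean space.

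\begin{proposition}\label{P:Cr}
Let $W$ be a positive function tending to infinity. For a residual set of $f\in\mathcal A$ there are $k_j\to\infty$ such that $\|f^{\pm k_j}\|_{C^j}<W(k_j)/j$ for every $j$.
\end{proposition}

\begin{proof}
The set of $f\in\mathcal A$ with $\|f^{\pm k}\|_{C^j}<W(k)/j$ for some $k\geq j$ is open. By Lemma~\ref{L:approx}, every twist is a limit of twists $f_k$ for which $f_k^{\,k}$ does not depend on $k$. So this set is dense.
\end{proof}

\begin{remark}\label{R:ham}
Lemma~\ref{L:approx} exhibits a nontrivial diffeomorphism as a limit of conjugates of maps tending to the identity. This cannot happen in a group with a continuous conjugation-invariant norm, such as Hofer's norm on Hamiltonian diffeomorphisms. This is why the construction has no symplectic counterpart.
\end{remark}

\section{Appendix: On volume-preserving isotopies}\label{S:appendix}

The material of this section is standard \cite{Mos,Ban}. We include it to fix the form in which it is used.

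The flux of a volume-preserving isotopy generated by $X_t$ is the class $\int_0^1[\iota_{X_t}\mu]\,dt\in H^{n-1}(M;\R)$. It is invariant under homotopies with fixed ends. The pairing of the flux of a loop with an integral class of degree one equals, up to sign, $\mu(M)$ times the value of that class on an orbit. So the fluxes of loops form a discrete group $\Pi$. The flux is thus a continuous homomorphism $\Diff_0(M,\mu)\to H^{n-1}(M;\R)/\Pi$, and its kernel $G$ is closed.

\begin{lemma}\label{L:extend}
Let $X$ be a connected manifold of dimension at least two with a volume form $\mu$, and let $P\subset X$ be a finite disjoint union of smooth closed balls. A volume-preserving embedding into $X$ of a neighbourhood of $P$ agrees on $P$ with a compactly supported volume-preserving diffeomorphism of $X$.
\end{lemma}

\begin{proof}
By the disc theorem \cite{Pal}, the embedding agrees near $P$ with a compactly supported diffeomorphism $\psi$. The form $\psi^*\mu-\mu$ has integral zero and compact support in the connected manifold $X\setminus P$. Moser's argument corrects $\psi$ by a diffeomorphism supported there.
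\end{proof}

Let $O\subset M$ be the interior of a compact codimension zero submanifold, and let $E\subset O$ be compact. Consider the forms supported in $E$ which have a compactly supported primitive in $O$. Their primitives can be chosen by a continuous linear operator, with supports in a fixed compact subset of $O$. This follows from the compactly supported Poincar\'e lemma by induction over a finite good cover. With this operator, Moser's correction depends continuously on the volume form and smoothly on parameters, and it is the identity when there is nothing to correct.

In the next two lemmas, the output is as small as we please provided that the input is small enough.

\begin{lemma}\label{L:small}
\
\begin{enumerate}
\item A small volume-preserving diffeomorphism supported in $E$ is the endpoint of a small volume-preserving isotopy supported in a fixed compact subset of $O$. If $O$ is a disjoint union of open balls, then it belongs to $G$.
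\item Let $P$ be a finite disjoint union of smooth closed balls, and let $P'\subset\Int P$ be obtained by shrinking each of them. If $g\in G$ is close to the identity on $P$, then $g$ agrees on $P'$ with a small element of $G$ supported in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), join the identity to the diffeomorphism along short geodesics and apply Moser's correction at each time. The endpoints do not change. For a union of balls the flux vanishes, because $H^{n-1}_c(O;\R)=0$.

For (2), interpolate along short geodesics between $g$ near $P'$ and the identity near $\partial P$. Apply Moser's correction in the connected shells forming $\Int P\setminus P'$. The result lies in $G$ by (1).
\end{proof}

\begin{lemma}\label{L:fragment}
Let $E\subset M$ be a compact codimension zero submanifold such that $H_1(E;\R)\to H_1(M;\R)$ is injective, and let $U_1,\dots,U_N$ be open sets covering $E$. Every sufficiently small $g\in G$ supported in $E$ is a product $g_1\cdots g_N$ of small elements $g_i\in G$ with compact support in $U_i$.
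\end{lemma}

\begin{proof}
Let $O\subset\bigcup U_i$ be the union of $E$ and a small open collar. Let $g_t$ be the isotopy given by Lemma~\ref{L:small}(1), and let $c(t)\in H^{n-1}_c(O;\R)$ be its flux up to time $t$. The image of $c(1)$ in $H^{n-1}(M;\R)$ is small and lies in $\Pi$, so it is zero. By Poincar\'e duality and the hypothesis on $E$, we get $c(1)=0$.

Choose a linear map $c\mapsto Y_c$ from $H^{n-1}_c(O;\R)$ to compactly supported divergence-free fields on $O$, such that $\iota_{Y_c}\mu$ represents $c$. Compose $g_t$ with the time-one map of $-Y_{c(t)}$. The new isotopy is small, still ends at $g$, and has zero flux up to every time. So its generator satisfies $\iota_{X_t}\mu=d\beta_t$, where the forms $\beta_t$ are small and supported in a fixed compact subset of $O$.

Let $\kappa_i\in C_c^\infty(U_i)$ be functions with sum $1$ near this compact set. Let $g^{(i)}\in G$ be the time-one map of the field corresponding to $d\big((\kappa_1+\dots+\kappa_i)\beta_t\big)$, so that $g^{(0)}=\id$ and $g^{(N)}=g$. Put $g_i:=(g^{(i-1)})^{-1}g^{(i)}$. The fields defining $g^{(i-1)}$ and $g^{(i)}$ agree outside the support of $\kappa_i$. So $g_i$ fixes every point whose trajectory misses that support. For small $g$, it therefore has compact support in $U_i$.
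\end{proof}

\begin{thebibliography}{99}

\bibitem{An} D.~V. Anosov, \emph{Existence of smooth ergodic flows on smooth manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{38} (1974), 518--545.

\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{Av} A. Avila, \emph{Distortion elements in $\mathrm{Diff}^\infty(\R/\Z)$}, arXiv:0808.2334.

\bibitem{Ban} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Mathematics and its Applications 400, Kluwer, 1997.

\bibitem{Bor} A. Borichev, \emph{Slow area-preserving diffeomorphisms of the torus}, Israel J. Math. \textbf{141} (2004), 277--284.

\bibitem{BKMS} M. Brandenbursky, J. K\k edra, M. Marcinkowski and E. Shelukhin, \emph{On quasimorphisms and distortion in homeomorphism groups}, arXiv:2512.15375.

\bibitem{CF} D. Calegari and M.~H. Freedman, \emph{Distortion in transformation groups}, with an appendix by Y. de Cornulier, Geom. Topol. \textbf{10} (2006), 267--293.

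\bibitem{Fa} A. Fathi, \emph{Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple}, Israel J. Math. \textbf{29} (1978), 302--308.

\bibitem{FH} J. Franks and M. Handel, \emph{Distortion elements in group actions on surfaces}, Duke Math. J. \textbf{131} (2006), 441--468.

\bibitem{GK} \'S.~R. Gal and J. K\k edra, \emph{On distortion in groups of homeomorphisms}, J. Mod. Dyn. \textbf{5} (2011), 609--622.

\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1591--1617.

\bibitem{GS} R.~E. Greene and K. Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{255} (1979), 403--414.

\bibitem{Kec} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

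\bibitem{Mil} E. Militon, \emph{\'El\'ements de distorsion de $\mathrm{Diff}_0^\infty(M)$}, Bull. Soc. Math. France \textbf{141} (2013), 35--46.

\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{Pal} R.~S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. \textbf{11} (1960), 274--277.

\bibitem{Pol} L. Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. \textbf{150} (2002), 655--686. Numbering as in arXiv:math/0111050.

\bibitem{PS} L. Polterovich and M. Sodin, \emph{A growth gap for diffeomorphisms of the interval}, J. Anal. Math. \textbf{92} (2004), 191--209.

\bibitem{Wil} F.~W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. (2) \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
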